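\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\bC}{\mathbf C}
\newcommand{\hD}{\widehat D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}

\title{The Least Willmore Energy of Surfaces of Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\beta_g$ be the least Willmore energy of a closed orientable surface of genus $g$ in $\R^3$. We prove that $\beta_g=8\pi-\frac{4\pi\log 2}{g}+o(\frac1g)$. Thus the Lawson surfaces are optimal to first order in $1/g$, as Kusner's conjecture predicts. After M\"obius transformations, minimizers converge to two orthogonal spheres, and their handles equidistribute along the circle of intersection.
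\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed surface immersed in $\R^3$, with area measure $\mu$, and let $H$ be the sum of its principal curvatures. The Willmore energy
\[
\W(\Sigma)=\frac14\int_\Sigma H^2d\mu
\]
is M\"obius invariant. In the round sphere $S^3$ it equals $\int(1+\frac14H^2)d\mu$. Denote by $\beta_g$ its infimum over orientable surfaces of genus $g$. This infimum is less than $8\pi$ and is attained by a smooth embedded surface \cite{Si93,BK,LY}.

An $L^2$ bound on $H$ is the critical case of Allard's regularity theory \cite{Al72}. Bi and Zhou \cite{BZ} showed that it still yields a bi-Lipschitz $W^{2,2}$ disk wherever the density ratio is close to one and $\int H^2$ is small. Minimizers of large genus lie where this theory stops: Kuwert, Li and Sch\"atzle \cite{KLS} proved that $\beta_g$ tends to $8\pi$, the energy at which points of density two appear. Their argument is by compactness and, as far as we know, no rate was available.

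Kusner \cite{Ku} conjectured that $\beta_g$ is the area of Lawson's minimal surface $\xi_{g,1}\subset S^3$ \cite{La}. For $g=1$ this is the theorem of Marques and Neves \cite{MN}; see \cite{KW} for a recent account of the problem. Heller, Heller and Traizet \cite{HHT} proved that
\begin{equation}\label{hht}
\operatorname{Area}(\xi_{g,1})=8\pi\Big(1-\frac{\log2}{2g+2}+O(g^{-2})\Big),
\end{equation}
which bounds $\beta_g$ from above. Our main theorem is the matching lower bound.

\begin{theorem}\label{main}
As $g\to\infty$,
\[
\beta_g=8\pi-\frac{4\pi\log 2}{g}+o\Big(\frac1g\Big).
\]
\end{theorem}

In particular $\xi_{g,1}$ has, up to $o(1/g)$, the least area among minimal surfaces of genus $g$ in $S^3$. The proof also determines the shape of minimizers.

\begin{theorem}\label{shape}
Let $\Sigma_g\subset S^3$ be a sequence of minimizers with $g\to\infty$. After passing to a subsequence and applying M\"obius transformations, the following hold.
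\begin{enumerate}
\item $\Sigma_g$ converges as a varifold to two orthogonal great spheres, and smoothly away from their common circle $\Gamma$.
\item The second fundamental form satisfies $|A|\le Cg$.
\item The measures $(8\pi g)^{-1}|A|^2\mu$ converge to the uniform probability measure on $\Gamma$.
\end{enumerate}
\end{theorem}

We do not prove that the minimizer is exactly $\xi_{g,1}$. We rely on the following theorem from a recent preprint of Bi, which extends work of Meeks and Wolf \cite{MW}.

\begin{theorem}[\cite{Bi}]\label{bi}
A connected, properly embedded minimal surface without boundary in $\R^3$, with density two at infinity, is a catenoid or a singly periodic Scherk surface.
\end{theorem}

Theorem \ref{bi} describes each handle at its own scale. The problem is to relate that scale to the global deficit $\delta=8\pi-\W$. We show that the deficit in Simon's monotonicity formula grows at least like $1/r$ as the radius $r$ decreases towards a handle, so that no handle is much smaller than $\delta$. There are two difficulties.

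Firstly, the growth must be followed through unboundedly many scales with no loss in the exponent, which a compactness argument cannot do. We obtain it from an area inequality (Lemma \ref{area}) that is asymptotically an equality on Scherk surfaces, with errors that are summable over the scales.

Secondly, the two sheets may be almost parallel, and then tilt can concentrate in catenoidal necks anywhere. We control this through the Hopf differential of the pair of sheets, and show that in this regime the deficit eventually grows faster than $1/r$. This rules the regime out for minimizers.

Once the sheets are known to be transverse, the handles are described by one function $\phi$ on a circle, and the constant $4\pi\log 2$ comes from a sharp inequality for $\phi$.

Several tools are adapted from earlier work. The Lipschitz approximations follow Allard, Almgren and Brakke (compare \cite{Me}). The use of the translation and dilation Jacobi fields near a singular axis follows Simon \cite{Si93b}; see also \cite{BeK}. The Calder\'on--Zygmund argument in Proposition \ref{conc} is modelled on Allard's strong constancy lemma \cite{Al86}. The inequality \eqref{circle} is known \cite{EHL}.

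Section \ref{basic} collects basic properties. In Section \ref{approx} we approximate surfaces close to two planes, uniformly in the angle. Section \ref{growth} proves the growth of the deficit, and Section \ref{final} proves the theorems.

We use the following notation. For $x\in\R^3$ we write $r=|x|$, $x'=(0,x_2,x_3)$, $\rho=|x'|$ and $\zeta=\Pi(x)=(x_1,x_2)\in\mathbb C$. Balls are $B_r(x)$ and planar disks are $U_r(\zeta)$. The unit normal is $N$, with $N_i=N\cdot e_i$ and $N_r=x\cdot N/r$. The sign of $H$ is fixed by $\int\dv_\Sigma X=\int H\,X\cdot N$. Integrals over subsets of $\Sigma$ are taken with respect to $\mu$. We pass to subsequences freely and usually omit the index $k$ of a sequence.

\section{Basic Properties}\label{basic}

Throughout, $\Sigma\subset\R^3$ is a M\"obius image of a minimizer, with the point $\infty$ deleted if it lies on the surface, and $\delta=8\pi-\W(\Sigma)>0$. Define
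\[
F(r)=\frac1r\int_{\Sigma\cap\partial B_r}|\nabla r|\,d\mathcal H^1,\qquad D(r)=8\pi-2F(r).
\]
The vector fields $x/r^2$ and $x$ give Simon's identities \cite{Si93}
\begin{equation}\label{mono}
F(r_2)-F(r_1)=\int_{B_{r_2}\setminus B_{r_1}}\Big(\frac{2N_r^2}{r^2}-\frac{HN_r}{r}\Big),\qquad
2\mu(B_r)=r^2F(r)+\int_{B_r}H\,x\cdot N .
\end{equation}
Since $\W=\frac14\int H^2+2F(\infty)$, it follows that
\begin{equation}\label{YZ}
D=Y+Z,\qquad Y(r)=\delta+\frac14\int_{\Sigma\setminus B_r}\Big(H-\frac{4N_r}{r}\Big)^2,\qquad Z(r)=\frac14\int_{B_r}H^2 .
\end{equation}
Thus $Y$ decreases, $Z$ increases, $\delta\le D\le8\pi$ and $D(0+)\ge4\pi$. Inversion in the unit sphere replaces $D(r)$ by $D(1/r)$. We also use the regularized deficit
\[
\hD(r)=\sup_{s>0}\ \min\{s/r,r/s\}^3D(s),
\]
which satisfies $\hD(s)\le\max\{s/r,r/s\}^3\hD(r)$. Summing \eqref{YZ} over dyadic annuli gives
\begin{equation}\label{S}
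\int_{B_r}H^2+r^{-4}\int_{B_r}(x\cdot N)^2\le C\hD(r).
\end{equation}

All balls satisfy $\mu(B_r(x))\le Cr^2$. If $x\in\Sigma$ and $\int_{B_r(x)}H^2$ is small, then $\mu(B_r(x))\ge cr^2$. For a unit vector $n$ and a cutoff function $\chi$ we have the Caccioppoli inequality
\begin{equation}\label{cacc}
\int\chi^2|N\times n|^2\le C\int(|D\chi|^2+\chi^2)(x\cdot n)^2+C\int\chi^2H^2 .
\end{equation}
If $\int_{B_1}H^2$ is small, the Michael--Simon inequality gives, for $p<\infty$,
\begin{equation}\label{sob}
\|f\|_{L^p(\Sigma\cap B_{1/2})}\le C_p\big(\|\nabla f\|_{L^2(\Sigma\cap B_1)}+\|f\|_{L^2(\Sigma\cap B_1)}\big).
\end{equation}
See \cite{Si83,Si93} for these facts.

\begin{lemma}\label{limits}
Let $V\ne0$ be a varifold limit of such surfaces $\Sigma_k$.
\begin{enumerate}
\item If $V$ is a stationary cone, then it is a plane or a sum of two planes, possibly equal.
\item If $\int_{B_R}H^2\to0$ for every $R$, then $V$ is a plane, a sum of two planes, a catenoid or a Scherk surface.
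\item The convergence is smooth on small balls in which $V$ is close to a plane of multiplicity one and $\int H^2$ is small.
\end{enumerate}
In particular, if $\hD(1)\to0$, then $V$ is a sum of two planes through the origin.
\end{lemma}

\begin{proof}
The varifold $V$ is integral \cite{Al72} and is a cycle mod $2$ \cite{Wh}. When it is stationary, its density ratios are at most $2$, because $F\le4\pi$.

In case (1) the link is a geodesic net \cite{AA} with even vertices. If some point of the link has density $2$, then $V$ is invariant along that ray. It then consists of four balanced half-planes, which form two planes. Otherwise the link is one great circle.

In case (2), if some point has density $2$, then $V$ is a cone about it. Otherwise $V$ is a smooth properly embedded minimal surface, by (1) and Allard's theorem. Each component has density $1$ or $2$ at infinity, and Theorem \ref{bi} applies.

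For (3), the critical Allard theorem \cite{BZ} shows that $\int|A|^2$ is small on a smaller ball. The $\eps$-regularity theorem for Willmore surfaces \cite{KS} then bounds all derivatives of $A$.
\end{proof}

Let $0<\vartheta\le\pi/2$, $a=\cos\frac\vartheta2$ and $b=\sin\frac\vartheta2$. The Scherk surface with angle $\vartheta$ and period $2\pi$ is
\begin{equation}\label{scherk}
\cos x_1=a^2\cosh(x_2/a)-b^2\cosh(x_3/b).
\end{equation}
As $\vartheta\to0$, this equation shows that around any points where $N$ stays away from $\pm e_3$, suitable dilations converge to a catenoid with vertical axis.

\begin{lemma}\label{scherklemma}
For a Scherk surface with angle $\vartheta$, period $L$ and axis parallel to $e_1$, one period carries $\int|A|^2=8\pi$ and $\int N_1^2=\fs(\vartheta)L^2$, where
\[
\fs(\vartheta)=-\frac1\pi\big(a^2\log a^2+b^2\log b^2\big)\le\frac{\log2}\pi ,
\]
with equality only for $\vartheta=\pi/2$. Moreover $rD(r)\to8\fs(\vartheta)L$ as $r\to\infty$.
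\end{lemma}

\begin{proof}
Let $L=2\pi$. The Gauss map $w$, projected from $e_1$, has degree one on a period, and the height differential is $dh=4\sin\vartheta\;w\,dw/(w^4-2w^2\cos\vartheta+1)$. We have $N_1^2d\mu=\frac14(|w|-|w|^{-1})^2|dh|^2$. Expanding in the unit disk gives
\[
\int N_1^2=16\pi\sum_{m\ge1}\frac{\sin^2m\vartheta}{(2m-1)2m(2m+1)} .
\]
The sum and the function $\frac\pi4\fs$ both solve $f''+f=-\frac14(1+\log ab)$ with $f(0)=f'(0)=0$, so they agree. Finally $D(r)=4\int_{\Sigma\setminus B_r}(x_1N_1+x'\cdot N)^2r^{-4}$. Here $x'\cdot N$ is bounded and $N_1$ decays exponentially away from the axis, which gives the limit.
\end{proof}

For smooth functions $f,h$ of $(x_1,\rho^2)$ and $X=fx'+he_1$, a direct computation gives
\begin{equation}\label{axi}
\dv_\Sigma X=\partial_\rho(\rho f)+\partial_1h+(f-\partial_1h)N_1^2-\big(Df\cdot N+\rho^{-1}\partial_\rho h\,N_1\big)\,x'\cdot N,
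\end{equation}
and $|Df\cdot N|\le C(|N_1|+|x'\cdot N|)$. Put $\Xi=\rho|N_1|+|x'\cdot N|$. Let $\fh$ be the measure of the set of $(x_1,\rho)\in(-2,2)\times(3,4)$ for which the corresponding circle about the $x_1$-axis meets $\Sigma$ in fewer than four points.

\begin{lemma}[Area inequality]\label{area}
If $\chi_0\ge0$ is smooth and supported in $(\frac12,2)$, then
\[
\int\chi_0D\,\frac{dr}r\le4\int\chi_0\frac{N_r^2}{r^2}+C\fh+C\int_{B_5\setminus B_{1/2}}\Xi\,\big(|x\cdot N|+|H|+\Xi\big).
\]
\end{lemma}

\begin{proof}
Let $\chi=\chi_0(r)/r^2$. Choose a smooth $m(x_1,\rho)\ge0$, supported in $3<\rho<4$, with $\int m\,d\rho=\int\chi\,d\rho$ for each $x_1$. Apply \eqref{axi} with $h=0$ and $f=\rho^{-1}\int_0^\rho(\chi-m)$. This $f$ is supported in $B_5\setminus B_{1/2}$, and $|f-\chi|\le C\rho^2$. On this annulus, $|N_1|\le C(|x\cdot N|+\Xi)$ and $\big||N_1|-|N_r|\big|\le C\Xi$. Hence, up to the last error term in the statement,
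\[
\int\chi(1+N_r^2)=\int m\,d\mu\ge4\iint\chi\,dx_1d\rho-C\fh=4\pi\int\chi_0\frac{dr}r-C\fh .
\]
The inequality is the area formula for the $1$-Lipschitz map $x\mapsto(x_1,\rho)$. The coarea formula gives $\int\chi_0F\,dr/r=\int\chi(1-N_r^2)$, and the lemma follows.
\end{proof}

\section{Approximation near Two Planes}\label{approx}

Let $\bC$ be a sum of two planes through $0$, with unit normals $n_1,n_2$. In suitable coordinates the planes are $\{\xi_j=0\}$, where
\[
\xi_1=x_3-\theta x_2,\qquad\xi_2=x_3+\theta x_2,\qquad0\le\theta\le1 .
\]
Put $d=\min_j|\xi_j|$ and $e=e_\bC=\min_j|N\times n_j|^2$. A point has \emph{type} $j$ if the last minimum is attained at $j$. At such a point, in a bounded region,
\begin{equation}\label{height}
|\xi_j|\le C(|x\cdot N|+\sqrt e).
\end{equation}
The optimal excess is $\E(r)=\min_\bC r^{-2}\int_{B_r}e_\bC$.

In this section we consider sequences $\Sigma_k$, $\bC_k$ such that, in a fixed ball $B$ about $0$, the $\Sigma_k$ converge to a sum of two planes through $0$ and
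\begin{equation}\label{hyp}
\int_B\big(e+(x\cdot N)^2+H^2\big)\le\eps^2,\qquad\eps\to0 .
\end{equation}
Every statement is local, and holds after $B$ is shrunk by a fixed factor, which we do not track. We keep only the part of $\Sigma$ in a vertical cylinder inside $B$ whose top and bottom it does not meet. By the usual contradiction argument, the estimates also hold for a single surface once the relevant quantities are small.

\begin{lemma}[Two graphs]\label{graphs}
For small $\lambda>0$ there are a planar set $G$ and $C$-Lipschitz functions $z^-\le z^+$ such that, over each point of $G$, $\Sigma$ consists of exactly two points, at heights $z^\pm$, at which $e\le\lambda^2$. The measure $\fb=1_{G^c}d\zeta+\Pi_*(\mu\llcorner\Pi^{-1}G^c)$ has mass
\[
\|\fb\|\le C\lambda^{-2}\mu(\{e>\lambda^2\}).
\]
If $\theta$ stays away from $0$ and $\lambda$ is small enough, then the number of points of each type is constant on $G$. Finally, if $B$ is large then $\fh\le C\int_Be$. These assertions use only that $\int_B(e+H^2)\to0$.
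\end{lemma}

\begin{proof}
Consider a stationary integral varifold in a cylinder, with normals in $\{n_1,n_2\}$. If $n_1=\pm n_2$, it is a sum of planes by the constancy theorem. Otherwise split it by type as $\mu_1+\mu_2$. The fields $\psi n_1$, $\psi n_2$ and $\psi e_1$ show that the two mutually singular measures $\mu_j$ are invariant along their respective planes, so it is again a sum of planes.

Let $\mathcal C_r=\Pi^{-1}U_r(\zeta)$, and call $r$ \emph{bad} for $\zeta$ if $\mu(\mathcal C_r\cap\{e>\lambda^2\})\ge\lambda^2r^2$. Suppose $\mu(\mathcal C_{2r})\le100r^2$ and $2r$ is not bad. By compactness, applied after vertical translations, $\Sigma\cap\mathcal C_r$ is then close to a finite sum of planes parallel to those of $\bC$. The closeness is scale invariant, holds both for varifolds and in Hausdorff distance, and improves as $\lambda\to0$.

There are two such planes at the top scale. Halving the radius repeatedly, we see that there remain two until the largest bad radius is reached. If $\theta$ stays away from $0$, their types do not change. In particular $\mu(\mathcal C_{5r})\le Cr^2$ at the largest bad radius.

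Let $G$ be the set of regular values of $\Pi|_\Sigma$ that have no bad radius. Vitali's lemma gives the bound on $\fb$. At each halving, the ordered heights of the two planes above $\zeta$ change by $O(r)$. So $z^\pm$ are Lipschitz on $G$, and we extend them.

Each circle in the definition of $\fh$ meets each of the two graphs at least twice. The circles that meet the graphs over $G^c$ form a set of measure at most $C|G^c|$.
\end{proof}

Over $G$ let $p_1,p_2$ be the gradients of the two sheets, put $J_j=(1+|p_j|^2)^{1/2}$ and $J_0=(1+\theta^2)^{1/2}$, and let $\mathsf T(p)=J\,\mathrm I-p\otimes p/J$. As a function of $\zeta$, $e$ denotes the sum of its two values on $G$, and $0$ elsewhere. Vector fields that depend only on $\zeta$ give
\begin{align}
-\dv\Big(1_G\sum_j\frac{p_j}{J_j}\Big)&=\Pi_*(HN_3\mu)+\dv O(\fb),\label{vert}\\
-\dv\Big(1_G\sum_j\mathsf T(p_j)\Big)&=\Pi_*\big(H(N_1,N_2)\mu\big)+\dv O(\fb).\label{hor}
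\end{align}
Let $s$ be the number of points of type $1$ minus the number of type $2$ over $G$, with $s=0$ elsewhere. Let $v=z^++z^-$.

\begin{lemma}\label{cases}
After possibly replacing $\bC$ by a double plane and $\eps$ by $C\eps$, one of the following holds:
\begin{enumerate}
\item[(I)] $\theta=0$;
\item[(II)] $\theta/\eps\to\infty$ and $|\{s\ne0\}|\le C\eps^2/\theta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\theta\le C\eps$ we may take $\theta=0$. Otherwise fix $\lambda$. The field $\theta se_2$ equals $\nabla v+O(\sqrt e+1_{G^c})$, and it also equals $J_01_G\sum p_j/J_j+O(\sqrt e)$. Take the curl of the first expression and use \eqref{vert} for the second. This gives
\[
\theta\nabla s=\dv(M+M')+m+m',
\]
where $M,m$ have $L^2$ norm at most $C\eps$, and $M',m'$ have mass at most $C\eps^2$. By Calder\'on--Zygmund theory, $\theta s$ is the sum of a constant, a function of $L^2$ norm $C\eps$, and a function of weak $L^1$ norm $C\eps^2$. Since $s$ is integer valued, it is constant outside a set of measure $C\eps^2/\theta^2$. If this constant is not zero, then $\int|N\times n_j|^2\le C\eps^2$ for one $j$.
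\end{proof}

In case (II) the two sheets can be continued through their crossing, with estimates that are uniform in $\theta$. Let $\mathcal A=\operatorname{diag}(1,J_0^{-2})$.

\begin{proposition}[Crossing graphs]\label{cross}
In case (II) there are a set $G'\subset G$ and $C\theta$-Lipschitz functions $u_1,u_2$ with the following properties.
\begin{enumerate}
\item Over $G'$ there is one point of each type $j$, and it satisfies $\xi_j=u_j$. The part $\Sigma'$ of $\Sigma$ not lying over $G'$ satisfies $|G'^c|+\mu(\Sigma')\le C\eps^2/\theta^2$. Also $\|u_j\|_{W^{1,2}}\le C\eps$ and $\|u_j\|_\infty\le C(\eps\theta)^{1/2}$.
\item If $H_j$ is the mean curvature of the sheet of type $j$ for the upward normal, then
\begin{equation}\label{eq}
\dv\mathcal A\nabla u_j=-J_01_{G'}H_j+m_j+\dv M_j,\qquad\|m_j\|_1+\|M_j\|_1\le C\eps^2/\theta .
\end{equation}
\item $\int_{\Sigma'}d^2\le C\eps^3/\theta$. If $\eps\le\Lambda\theta^{1+\alpha}$ with $\alpha>0$, then $\sup_\Sigma d\le C_{\alpha,\Lambda}(\eps\theta)^{1/2}$.
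\end{enumerate}
\end{proposition}

\begin{proof}
(1) The measure $\varsigma=(e+\theta^21_{s\ne0})d\zeta+\fb$ has mass at most $C\eps^2$. We claim that if $\varsigma(U_{2r}(\zeta))\le4\eta^2\theta^2r^2$ with $\eta$ small, then there are constants $c_j$ such that, over $99\%$ of $U_r(\zeta)$, there is one point of each type $j$ and it has $|\xi_j-c_j|\le\theta r$.

To see this, rescale to $r=1$ and let $\eta\to0$. Use coordinates $(\zeta,(x_3-c)/\theta)$, where $c$ is the mean of $z^+$ or of $z^-$. Let $\nu_j$ be the limit of Lebesgue measure lifted to the sheet of type $j$. Test the first variation with $\Psi\nabla\xi_1$, $\Psi\nabla\xi_2$ and $\Psi e_1$, where $\Psi$ is a fixed test function of the new coordinates. In the first two identities the main terms have size $\theta$ and the errors are $O(\int\sqrt e+\int|H|+\|\varsigma\|/\theta)=o(\theta)$. In the third the errors are $o(1)$.

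It follows that $\nu_1$ is invariant along $(0,1,1)$, that $\nu_2$ is invariant along $(0,1,-1)$, and that $\nu_1+\nu_2$ is invariant along $e_1$. Then $\partial_1\nu_1=-\partial_1\nu_2$ is invariant under vertical translations, so it vanishes, the masses being finite. Thus each $\nu_j$ is a superposition of parallel planes. The functions $z^\pm/\theta$ have gradients bounded in $L^2$, so $\nu_1+\nu_2$ is a sum of at most two graphs of unit density. Hence each $\nu_j$ is zero or a single plane of unit density. The two choices of $c$ capture all the mass, and the claim follows.

Let $G'$ be the set of points of $G\cap\{s=0\}$ at which $\varsigma(U_r)\le\eta^2\theta^2r^2$ for all $r$. The maximal inequality bounds its complement. The constants $c_j$ of overlapping disks of comparable radius $r$ differ by $O(\theta r)$. So the value $u_j$ of $\xi_j$ on the sheet of type $j$ is $C\theta$-Lipschitz on $G'$, and we extend it. The $W^{1,2}$ bound follows from \eqref{height} and Poincar\'e's inequality. The $L^\infty$ bound follows from $\|\nabla u_j\|_4\le C(\eps\theta)^{1/2}$.

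(2) On $G'$ we have $p_1=\theta e_2+\nabla u_1$ and $p_2=-\theta e_2+\nabla u_2$. Therefore
\[
\sum_j\frac{p_j}{J_j}=\frac{\mathcal A\nabla(u_1+u_2)}{J_0}+O(e),\qquad
\sum_j\mathsf T(p_j)e_2=\frac{2e_2-\theta\mathcal A\nabla(u_1-u_2)}{J_0}+O(e).
\]
On $G\setminus G'$ these expansions hold with errors $O(\theta+\sqrt e)$ and $O(\theta^2+e)$ respectively. Insert them in \eqref{vert} and in the second component of \eqref{hor}, divide the latter by $\theta$, and take the sum and the difference.

(3) The function $\tilde d=\min_j|\xi_j-u_j\circ\Pi|$ is $C$-Lipschitz, vanishes on $\Sigma\setminus\Sigma'$, and satisfies $|\nabla\tilde d|\le C(\theta+\sqrt e)$. By (1), \eqref{height} and \eqref{sob}, $\|\tilde d\|_{L^p}\le C_p\eps$. H\"older's inequality on $\Sigma'$ gives the first assertion. The lower area bound gives $\sup\tilde d\le C_p\eps^{p/(p+2)}$, which is at most $C(\eps\theta)^{1/2}$ when $p$ is large in terms of $\alpha$.
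\end{proof}

We say that functions $f_k\ge0$ on $\Sigma_k$ are \emph{equi-integrable} if $\int_{E_k}f_k\to0$ whenever $\mu(E_k)\to0$. In both cases $d^2/\eps^2$ is equi-integrable, by \eqref{sob} in case (I) and by Proposition \ref{cross} in case (II). Below, $V$ denotes either $e_1$ or the field $x/|x|$; in the second case we work away from the origin.

\begin{lemma}\label{slopes}
Suppose that $\theta\to0$, or that $(N\cdot V)^2/\eps^2$ is equi-integrable. Then, locally, $\mu(\{e>\lambda^2\})=o(\eps^2)$ for every $\lambda>0$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ and let $\lambda'\ll\lambda$. If $e(x)>\lambda^2$, let $B_x=B_r(x)$ be the largest ball about $x$ with $\int_{B_x}e\ge\lambda'^2r^2$. Then $r\le\eps/\lambda'$. Blow-ups of such balls are described by Lemma \ref{limits}(2), and satisfy $\int_{B_R}e\le\lambda'^2R^2$ for $R\ge1$. By Besicovitch's theorem it suffices to show that
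\[
\mu(\overline B_x\cap\{e>\lambda^2\})\le\eta\lambda'^2r^2+C\int_{B_x}(N\cdot V)^2,
\]
without the last term if $\theta\to0$. Indeed, the union of the selected balls has area tending to zero.

If a blow-up consists of planes, those meeting $\overline B_1$ have $e\le C\lambda'^2<\lambda^2$, so the left side is $o(r^2)$. This is the case whenever $\int_{B_x}(N\cdot V)^2=o(r^2)$.

It remains to treat $\theta\to0$ and a catenoid or Scherk surface whose asymptotic planes are within $C\lambda'$ of the horizontal. For small $\lambda'$, the remark after \eqref{scherk} shows that near each point of $\overline B_1\cap\{e\ge\lambda^2\}$ the surface is close to a small vertical catenoid, on an arbitrarily large multiple of its size. On a vertical catenoid $\{e\ge\lambda^2\}$ has finite area, while $\int e=\infty$. So each such point is the centre of a ball in $B_2$ on which the area of $\{e\ge\lambda^2\}$ is at most $c\eta\int e$. Another application of Besicovitch's theorem completes the proof.
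\end{proof}

Regard $p_1,p_2$ as complex numbers. With $\tau=\theta+\eps$, define
\[
P=1_G(p_1+p_2),\qquad Q=1_G\,\tau^{-1}(p_1^2+p_2^2+2\theta^2).
\]

\begin{proposition}[Concentration]\label{conc}
Assume (I) or (II). If $(N\cdot V)^2/\eps^2$ is equi-integrable, then $e/\eps^2$ is locally equi-integrable.

In case (I), with no assumption on $N\cdot V$, the functions $P/\eps$ and $Q/\eps$ converge in measure to antiholomorphic functions of $L^1$ norm at most $C$, on any open set over which $\int H^2=o(\eps^2)$.
\end{proposition}

\begin{proof}
Suppose first that $\theta$ stays away from $0$. Then $s=0$ on $G$, and Lemma \ref{slopes} gives $|G'^c|+\mu(\Sigma')=o(\eps^2)$ and $\int e^{3/2}=o(\eps^2)$. Hence $\int|M_j||\nabla u_j|=o(\eps^2)$. Testing \eqref{eq} with a cutoff times $u_j$ shows that the energy of $u_j/\eps$ converges to that of its weak limit. So $\nabla u_j/\eps$ converges strongly in $L^2$, which proves the assertion.

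Now let $\theta\to0$. By Lemma \ref{slopes} we may let $\lambda\to0$ so slowly that $\|\fb\|=o(\eps^2)$. By Lemma \ref{cases} and \eqref{vert}, the same energy argument applies to $v$. It shows that $P/\eps$ converges strongly in $L^2$, to the gradient of a function which is harmonic where $H=o(\eps)$.

The matrix $\mathsf T(p)$ is even in $p$. It equals $\mathrm I$, minus the trace-free part of $p\otimes p$, plus terms of fourth order in $p$. These last terms differ from their value at $\theta e_2$ by $O(\theta^3\sqrt e+e^2)$. Since $|(N_1,N_2)|\le C(\theta+\sqrt e)$, equation \eqref{hor} becomes
\[
\partial Q=\dv(M_0+M_1)+m_0+m_1 ,
\]
with
\[
\|M_0\|_2=o(\eps),\quad\|M_1\|_1=o(\eps^2/\tau),\quad\|m_0\|_2\le C\|H\|_2,\quad\|m_1\|_1\le C\|H\|_2\,\eps/\tau .
\]
Also $\|Q\|_1\le C\eps$. Make a Calder\'on--Zygmund decomposition of $M_1$ at height $\tau$, and let $\Omega$ be the union of the doubled bad squares. Then $|\Omega|=o(\eps^2/\tau^2)$, and the good part has $L^2$ norm $o(\eps)$. Inverting $\partial$, we obtain locally $Q=Q_0+Q_1+Q_2$, where:
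\begin{itemize}
\item $Q_0/\eps$ is precompact in $L^2$;
\item $Q_1$ is the Cauchy transform of $m_1$, so $\tau Q_1/\eps^2$ is precompact in $L^1$;
\item $Q_2$ is the singular integral of the bad part of $M_1$, so $\int_{\Omega^c}|Q_2|=o(\eps^2/\tau)$, and $\int\psi Q_2=o(\eps^2/\tau)$ for every test function $\psi$.
\end{itemize}
This proves the assertion on convergence in measure.

Solving the quadratic equation for $p_1,p_2$ in terms of $P,Q$ gives
\[
e\le C\big(\eps^2+|P|^2+|Q_0|^2+\tau|Q_1|+\tau|Q_2|\big).
\]
So $e/\eps^2$ is equi-integrable off $\Omega$. The three properties above also give $\int_\Omega\psi\,\tau Q=o(\eps^2)$, and therefore
\[
\int_{\Omega\cap G}\psi\,(p_1^2+p_2^2)=o(\eps^2).
\]
Let $w=1$ if $V=e_1$, and $w=\zeta/|\zeta|$ otherwise. Take $\psi=\chi\bar w^2$ with $\chi\ge0$. Since $\operatorname{Re}(\bar w^2p^2)=2(p\cdot w)^2-|p|^2$, we find
\[
\int_{\Omega\cap G}\chi\sum_j|p_j|^2=2\int_{\Omega\cap G}\chi\sum_j(p_j\cdot w)^2+o(\eps^2).
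\]
In both cases $|p_j\cdot w|\le C(|N\cdot V|+d+\theta)$. As $\tau^2|\Omega|=o(\eps^2)$, the right side is $o(\eps^2)$.
\end{proof}

\begin{proposition}[Rigidity]\label{rigid}
Assume \eqref{hyp} and $\int_B\big((x\cdot N)^2+|x|^2H^2\big)=o(\eps^2)$. Then $\E=o(\eps^2)$ on a smaller ball.
\end{proposition}

\begin{proof}
On a graph $z$ we have $J\,x\cdot N=z-\zeta\cdot\nabla z$. So the limits of $u_j/\eps$ in case (II), and of $z^\pm/\eps$ in case (I), are homogeneous of degree one.

In case (II), \eqref{eq} shows that $\nabla u_j/\eps$ converges in measure and that the limit of $u_j/\eps$ is $\mathcal A$-harmonic off the origin. Hence this limit is linear.

In case (I), the limit of $v/\eps$ is linear for the same reason. The functions $(p_1-p_2)^2/\eps^2$ converge in measure to $\overline\Phi$, where $\Phi$ is integrable, and holomorphic off the origin. The limit of $(z^+-z^-)/\eps$ is $|\operatorname{Re}(\zeta\sqrt\Phi)|$. Homogeneity forces $\sqrt\Phi=c+ic'/\zeta$ with $c'$ real, and integrability forces $c'=0$.

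In both cases we obtain cones $\bC'$ such that $e_{\bC'}\le C(e+\eps^2)$ and $e_{\bC'}/\eps^2\to0$ in measure. Proposition \ref{conc} with $V=x/|x|$ gives $\int e_{\bC'}=o(\eps^2)$ on annuli.

To treat the origin, let $\Psi=x_1\chi(r/t)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Apply \eqref{axi} with $f=-\partial_1\Psi$ and $h=\partial_\rho(\rho\Psi)$. The first two terms cancel, and $\dv_\Sigma X=-2N_1^2$ in $B_t$. Thus, for fixed $t$,
\[
\int_{B_t}N_1^2\le C\int_{B_{2t}\setminus B_t}\Big(N_1^2+\frac{(x\cdot N)^2}{t^2}\Big)+C\int_{B_{2t}}|H|\big(t|N_1|+|x\cdot N|\big)\le(Ct+o(1))\eps^2 .
\]
So $N_1^2/\eps^2$ is equi-integrable, and we conclude by Proposition \ref{conc} with $V=e_1$.
\end{proof}

\section{Growth of the Deficit}\label{growth}

We begin with two consequences of Proposition \ref{rigid}.

\begin{lemma}\label{excess}
$\E(r)\le C\hD(r)$.
\end{lemma}

\begin{proof}
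Otherwise $\hD(1)=o(\E(1))$ along a sequence. The function $\E$ is bounded, so we may dilate by a radius $r\ge1$ that maximizes $\E(r)/r^3$. After this dilation, $\E(R)\le R^3\E(1)$ for $R\ge1$, and still $\hD(1)=o(\E(1))$. Lemma \ref{limits}, \eqref{S} and Proposition \ref{rigid} now give $\E(1)=o(\E(1))$, which is absurd.
\end{proof}

\begin{lemma}\label{three}
There are small constants $\lambda_0,d_0>0$ such that $\hD(r)\le d_0$ implies
\[
\max\{\hD(\lambda_0r),\hD(r/\lambda_0)\}\ge2\hD(r).
\]
\end{lemma}

\begin{proof}
Suppose that this fails at $r=1$, with $\lambda_0\to0$ and $\eps^2=\hD(1)\to0$. By the monotonicity of $Y$ and $Z$, we have $\hD\le4\eps^2$ on $[\lambda_0,1/\lambda_0]$. So the supremum defining $\hD(1)$ is attained in $[\frac12,2]$, at a radius where $Y$ or $Z$ is at least $\eps^2/2$. Hence $D\ge\eps^2/2$ on $[\lambda_0,\frac12]$ or on $[2,1/\lambda_0]$.

Within this interval we can choose a new unit of length such that $Y$ and $Z$ vary by $o(\eps^2)$ on every fixed annulus. Then $H^2$ and $N_r^2$ have integral $o(\eps^2)$ on every fixed annulus. Lemma \ref{excess} and Proposition \ref{rigid} give $\E=o(\eps^2)$ on every fixed ball. Use the axis of an optimal cone in Lemma \ref{area}, and bound $\fh$ by Lemma \ref{graphs}. We obtain $\int\chi_0D\,dr/r=o(\eps^2)$, a contradiction.
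\end{proof}

The distance from a single plane is measured by
\[
\Theta(r)=\min_{|n|=1}\ r^{-4}\int\chi^2(|x|/r)\,(x\cdot n)^2,
\]
where $\chi$ is a fixed cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{lemma}\label{theta}
\begin{enumerate}
\item $|\Theta(s)^{1/2}-\Theta(r)^{1/2}|\le C\hD(r)^{1/2}$ for $r/2\le s\le r$.
\item If $\hD(r)\le d_0$, then $D(s)\le C(r/s)^3\big(\Theta(Cr)+Z(2Cr)\big)$ for $s\le r$.
\item There is $C_1\ge4$ such that for every small $\lambda$ there is $\eps_0>0$ with the following property. If $\hD(1)\le d_0$, $\Theta(1)\le\eps_0$, $Z(2)\le\eps_0\Theta(1)$ and $\Theta(\lambda)\ge C_1\Theta(1)$, then $\Theta(\lambda^2)\ge\lambda^{-3/2}\Theta(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $I(r)$ be the quantity minimized in the definition, for a fixed $n$. The field $\chi^2(x\cdot n)^2x$ and \eqref{S} give $|rI'|\le C(I\hD)^{1/2}+C\hD$. Integrate this inequality.

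(2) Let $M=\Theta(Cr)+Z(2Cr)$. By \eqref{cacc} and \eqref{sob} with $p=4$, we have $\Theta(t)\le C(r/t)^3M$ for $t\le Cr/4$. We may assume that $(r/s)^3M$ is small, since $D\le8\pi$. Then at every scale between $s$ and $r$ the surface is close to a multiple of a plane. The multiplicity cannot jump, so it is $2$. Now apply \eqref{cacc} and Lemmas \ref{area} and \ref{graphs} at scale $s/2$, and use $D(s)\le D(t)+Z(s)$ for $t\le s$.

(3) Take a sequence with $\eps^2=\Theta(1)\to0$ and $Z(2)=o(\eps^2)$. By \eqref{cacc} we are in case (I) near the origin. On $G$ we have $|p_j|^2\le C(|P|^2+\eps|Q|)$. So by Proposition \ref{conc}, the limits of $z^\pm/\eps$ are $C$-Lipschitz near $0$. Let $a^2$ be the sum of the squares of their values at $0$. Since $d^2/\eps^2$ is equi-integrable, for small $t$ we get
\[
c\,a^2t^{-2}-C\le\lim\Theta(t)/\eps^2\le C\,a^2t^{-2}+C .
\]
Taking $t=\lambda$ and $t=\lambda^2$ proves the claim, if $C_1$ is large and $\lambda$ is small.
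\end{proof}

The next lemma is the sharp step. It says that $rD(r)$ is almost decreasing in $r$. Fix a smooth $\psi\ge0$ supported in $(\frac12,2)$, monotone on each side of $1$, with $\sum_i\psi(2^ir)=1$.

\begin{lemma}\label{sharp}
Given $\alpha,\kappa\in(0,1)$ and $\Lambda$, there are $\gamma,\omega_0,C>0$ with the following property. Suppose that $\omega\le\omega_0$ and
\begin{gather*}
\hD(R)\le\Lambda\eps^2\max\{R^{-1},R^{-\kappa}\}\quad\text{for }\omega\le R\le1/\omega,\\
Z(1/\omega)\le\Lambda\omega^\kappa\eps^2,\qquad\eps^2\le\Lambda\omega\,\Theta(1)^{1+\alpha}.
\end{gather*}
Then $\int\psi\,d(rD)\le C\omega^\gamma\eps^2$.
\end{lemma}

\begin{proof}
Let $\lambda=\omega^{\gamma_1}$, with $\gamma_1>0$ small. We write $o_*$ for any quantity bounded by $C\lambda^{-C}\omega^c$, with constants independent of $\gamma_1$. Dilate by $\lambda$, so that the scale of interest becomes $\lambda$.

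By Lemma \ref{excess}, \eqref{hyp} holds at the unit scale with $\eps_1^2=C\lambda^\kappa\eps^2$ in place of $\eps^2$. By Lemma \ref{theta}(1), the values of $\Theta$ at the scales $\lambda$ and $1$ are comparable. So we are in case (II), with $\eps_1/\theta\le C\omega^{1/2}$ and $\eps_1\le C\theta^{1+\alpha}$.

By \eqref{eq}, $u_j$ is the sum of three functions: an $\mathcal A$-harmonic function $\bar u_j$ of size $O(\eps_1)$, a function of $W^{2,2}$ norm $O(\|H\|_2)$, and a function of $L^{3/2}$ norm $O(\eps_1^2/\theta)$. The last one has $L^3$ norm $O(\eps_1)$. Interpolating, $\|u_j-\bar u_j\|_2\le o_*\eps$.

Next, integrate $u_j-\zeta\cdot\nabla u_j$ against a bump function of unit mass on $U_{\lambda^2}$. After an integration by parts, the result is $\bar u_j(0)+O(\lambda^2\eps_1)+o_*\eps$. On $G'$ the integrand is $\pm J\,x\cdot N$. So by \eqref{S} at the scale $\lambda^2$, where $\hD\le C\eps^2/\lambda$, the result is also $O(\lambda^{3/2}\eps)+o_*\eps$. Hence $|\bar u_j(0)|\le(C\lambda^{3/2}+o_*)\eps$. With Proposition \ref{cross}(3) we obtain
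\begin{equation}\label{small}
\lambda^{-4}\Big(\sum_j\int_{U_{10\lambda}}u_j^2+\int_{B_{10\lambda}}d^2\Big)\le(C\lambda^\kappa+o_*)\eps^2 .
\end{equation}

Let $\rho_1=C(\eps_1/\theta)^{1/2}$, which is much smaller than $\lambda$. By Proposition \ref{cross}(3), the set $\Sigma\cap\{\rho>\rho_1\}$ lies in $\{d<\theta\rho/10\}$. It therefore splits into four disjoint wings, one near each half-plane of $\bC$. A vertical segment over a point of $G'$ crosses a wing once. By invariance of the intersection number mod $2$, every circle about the axis in this region meets every wing. Thus $\fh=0$ at the scale $\lambda$.

For either $j$ we have $\Xi\le C(|\xi_j|+\rho|N\times n_j|)$. On $\{\rho>2\rho_1\}$, take the $j$ of the wing, and apply \eqref{cacc} to that wing with $\chi$ equal to $(\rho-\rho_1)_+$ times a cutoff. On $\{\rho\le2\rho_1\}$, take $j$ to be the type of the point. Then $|\xi_j|=|u_j|$ over $G'$, and $|\xi_j|\le d+4\theta\rho_1$ on $\Sigma'$. Together with \eqref{small} and $\mu(\Sigma')\le C\eps_1^2/\theta^2$, this gives, after dilating back,
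\[
\int_{B_5}\Xi^2\le(C\lambda^\kappa+o_*)\eps^2 .
\]
Choose $\gamma_1$ so small that the factor on the right is a positive power of $\omega$.

Finally, \eqref{mono} gives $\int\chi_0\,dD=-\int\chi_0(4N_r^2/r^2-2HN_r/r)$. Add this identity to Lemma \ref{area} with $\chi_0=r\psi$. The terms containing $N_r^2$ cancel, and the remaining terms are at most $C\omega^\gamma\eps^2$.
\end{proof}

Suppose that Lemma \ref{sharp} applies, after dilation, at every dyadic $r\in[r_1,r_2]$, with $\eps^2=T/r$ and $\omega=\omega(r)$. Summing and integrating by parts, we get
\begin{equation}\label{sum}
\sup_{r_1/2\le s\le r_1}sD(s)\ \ge\ \inf_{r_2\le s\le2r_2}sD(s)-CT\sum_r\omega(r)^\gamma .
\end{equation}

\begin{proposition}\label{key}
Suppose that $\hD(1)\le d_0$ and $\hD(\lambda_0)\ge2\hD(1)$. Let $r_*$ be the largest $r\le1$ with $\hD(r)\ge d_0$. Then
\[
r_*\ge c\,\hD(1)\big(\hD(1)+\Theta(1)\big)^{-1/6}.
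\]
\end{proposition}

\begin{proof}
By Lemma \ref{three}, the doubling of $\hD$ persists down to $r_*$. So there is $\kappa\in(0,1)$ with
\begin{equation}\label{grow}
\hD(r)\le C(s/r)^\kappa\hD(s)\qquad\text{for }r_*\le s\le r\le1 .
\end{equation}
By the monotonicity of $Y$ and $Z$,
\begin{equation}\label{outer}
\sup_{s\ge r}(r/s)^3D(s)\le Y(r)+\hD(1)\qquad\text{for }r\le1 .
\end{equation}
Put $\alpha=\kappa/12$. For a small constant $c_1$, let $r_c\ge r_*$ be the largest $r\le1$ with $\hD(r)\ge c_1\Theta(r)^{1+\alpha}$. By \eqref{grow} and Lemma \ref{theta}(1), $\Theta$ is comparable to $\Theta_1=\Theta(1)$ on $[r_c,1]$.

\emph{Step 1: $\hD(1)\le Cr_c\hD(r_c)$.} Fix a small $r_a$ and a large $K$. If $r_c\ge r_a$, the claim follows from \eqref{grow}. Otherwise $\hD(r_c)$ is comparable to $\Theta_1^{1+\alpha}$. Let $T$ be the maximum of $r\hD(r)$ on $[r_c,r_a]$, attained at $r_b$, and put $r_d=KT/\Theta_1^{1+\alpha}$. Note that $\hD(1)\le CT/r_a$ and $r_d\ge cKr_c$.

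It suffices to find $r\in[r_c,r_a]$ with $r\hD(r)\ge cT$ and $\hD(r)\ge c\Theta_1^{1+\alpha}$. Indeed, \eqref{grow} then gives $r_c\ge cr$, so that $r_c\hD(r_c)\ge cT$. If $r_b\le100r_d$, we take $r=r_b$.

Suppose that $r_b>100r_d$. By maximality, the supremum defining $\hD(r_b)$ is attained at a radius $s\ge r_b$. For small $r_a$, \eqref{outer} and \eqref{grow} then give $Y(r_b)\ge T/(2r_b)$. Hence $sD(s)\ge T/20$ for $r_b/10\le s\le r_b$. At each $r\in[r_d,r_b]$, Lemma \ref{sharp} applies with $\eps^2=T/r$ and $\omega(r)=r+r_d/(Kr)$. Its hypotheses follow from \eqref{grow} and the definition of $T$, with $\Lambda$ independent of $r_a$ and $K$. The error in \eqref{sum} is at most $CT(r_a^\gamma+K^{-\gamma})$, which we may assume is at most $T/40$. So $rD(r)\ge T/40$ for some $r$ comparable to $r_d$, as required.

\emph{Step 2.} Dilate so that $r_c=1$, and put $D_c=\hD(1)$ and $M=D_c+\Theta(1)$. Then $D_c\ge cM^{1+\alpha}$, and $M$ is at most a constant times the original value of $\hD(1)+\Theta(1)$. By Step 1, it remains to prove $r_*\ge cD_cM^{-1/6}$. If $M$ is not small, this follows from \eqref{grow}.

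Choose $\lambda$ in Lemma \ref{theta}(3) so small that $C_1\le\lambda^{-\kappa/2}$. Let $r_j=r_0\lambda^j$, where $r_0$ is a small constant. As long as $r_j\ge Cr_*$, Lemma \ref{theta}(2), \eqref{outer} and \eqref{grow} give
\[
c\,r_j^{-\kappa}D_c\le\hD(r_j)\le C\Theta(r_j),\qquad Z(2r_j)\le\eps_0\Theta(r_j).
\]
While $\Theta(r_{j+1})<C_1\Theta(r_j)$, we also have $\Theta(r_j)\le Cr_j^{-\kappa/2}M$. These inequalities force $r_j\ge cM^{2\alpha/\kappa}=cM^{1/6}$ and $\hD(r_j)\le C\Theta(r_j)\le CM^{1-\alpha}$. So, well before $r_*$ is reached, there is an index $i$ with
\[
\Theta(r_{i+1})\ge C_1\Theta(r_i),\qquad r_i\ge cM^{1/6},\qquad\Theta(r_i)\ge cD_c .
\]
From then on, Lemma \ref{theta}(3) shows that $\Theta$ grows by the factor $\lambda^{-3/2}$ at each step, until $r_j<Cr_*$ or $\Theta(r_j)>\eps_0$. In the second case the last jump of $\Theta$ gives $\hD(r_j)\ge c$ by Lemma \ref{theta}(1), and so $r_*\ge cr_j$ by \eqref{grow}. In both cases
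\[
r_*\ge c\,r_iD_c^{2/3}\ge cM^{1/6}D_c^{2/3}\ge cD_cM^{-1/6}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{shape}}\label{final}

Let $\Sigma$ run through a sequence of minimizers with $g\to\infty$. Constants may now depend on the sequence. By \eqref{hht},
\begin{equation}\label{lower}
\liminf g\delta\ge4\pi\log2 .
\end{equation}
By the Gauss--Bonnet theorem, $\int|\mathring A|^2=8\pi g+O(1)$.

\subsection{The size of the handles}

The quantity $|x-y|^2|\mathring A(x)||\mathring A(y)|$ is M\"obius invariant. Send a maximizing pair of points to $0$ and $\infty$. Then $|\mathring A|$ is maximal at $0$, both on $\Sigma$ and on its inversion in the unit sphere. Dilate so that the two maxima agree, and call their value $1/\ell$. Since $g\to\infty$, we have $\ell\to0$.

\begin{lemma}\label{necks}
On $\Sigma$ and on its inversion, $|A|\le C/\ell$. Moreover
\begin{equation}\label{ends}
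\lim_{K\to\infty}\limsup_{g\to\infty}\Big(D(K\ell)+D\big(\tfrac1{K\ell}\big)\Big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
If $\ell\max|A|\to\infty$, blow up at a maximum of $|A|$. The limit is umbilic and not flat, so it is a round sphere. This is impossible, because $\Sigma$ is connected and unbounded.

Thus $\Sigma/\ell$ converges smoothly to a surface $M$, possibly with multiplicity, with $|\mathring A(0)|=1$. By \eqref{YZ} its tangent cones at infinity are stationary cones, so Lemma \ref{limits}(1) applies. If they consist of two planes, then $F\to4\pi$ at infinity on $M$, which gives the first half of \eqref{ends}.

Suppose that a tangent cone is a single plane. Then $\int_MH^2>0$, since otherwise $M$ would be flat. By Lemma \ref{limits}(3), there are arbitrarily large $K$ such that $\Sigma$ is smoothly close to a flat annulus near $\partial B_{K\ell}$. The part of $\Sigma$ inside this sphere has bounded genus. Replacing it by a disk gives surfaces whose genus tends to infinity and whose energy is at most $8\pi-c$. This contradicts $\beta_g\to8\pi$ \cite{KLS}. The second half of \eqref{ends} follows by inversion.
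\end{proof}

\begin{lemma}\label{decay}
Any sequence satisfying \eqref{ends} has $\hD(r)\le C\ell(r+1/r)$ for all $r$. If in addition $\delta\ge c\ell$, then it converges to two distinct planes.
\end{lemma}

\begin{proof}
By \eqref{ends} and the monotonicity of $Y$ and $Z$, we have $\hD<d_0$ on $[C\ell,1/(C\ell)]$. Outside this interval the bound is trivial. At a radius $r$ inside it, Lemma \ref{three} shows that Proposition \ref{key} applies after a dilation and possibly an inversion. There $r_*\le C\ell\max\{r,1/r\}$, and the bound follows. At $r=1$ we have $\hD(1)\ge\delta$. So if $\delta\ge c\ell$, the same proposition shows that $\Theta(1)$ stays away from zero.
\end{proof}

If $|A|\le1/r$ on $B_{2r}(x)$, then
\begin{equation}\label{jac}
\int_{B_r(x)}|A|^2\le C\int_{B_{2r}(x)}\big(r^{-2}N_1^2+H^2\big).
\end{equation}
Indeed, $|A|^2\le C(|\nabla N_1|^2+H^2+|A|^2N_1^2)$, and one tests the equation $\Delta N_1+|A|^2N_1=\nabla H\cdot e_1$ with a cutoff times $N_1$.

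By Lemmas \ref{excess} and \ref{decay}, $\int_{B_2}N_1^2\le C\ell$ for the axis of an optimal cone. So \eqref{jac} with $r=c\ell$, applied to $\Sigma$ and to its inversion, gives $g\le C/\ell$. Also $\delta\le D(1)\le C\ell$. In view of \eqref{lower},
\begin{equation}\label{comp}
\delta,\quad\ell,\quad1/g\quad\text{are comparable.}
\end{equation}
By Lemma \ref{decay}, $\Sigma$ converges to two distinct planes. Let $\vartheta\in(0,\pi/2]$ be their angle.

\subsection{The limit problem on the circle}

Let $\bC$ be an optimal cone for $\Sigma$ in a large ball, rotated so that its axis is $e_1$. Then \eqref{hyp} holds in case (II), with $\eps^2=C\delta$. The same is true for the inversion of $\Sigma$, with the same cone. Indeed, the two optimal cones differ by $O(\sqrt\delta)$, as one sees on an annulus.

Transfer everything to $S^3$ by stereographic projection, and use coordinates $(\cos\rho\,e^{it},\sin\rho\,e^{i\varphi})$. The cone becomes two great spheres through the circle $\Gamma=\{\rho=0\}$. In this subsection $N$, $H$ and $\mu$ refer to $S^3$, and $N_t=N\cdot\partial_t$, $N_\rho=N\cdot\partial_\rho$.

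By Proposition \ref{cross}, the normal displacements of the two crossing graphs, divided by $\sqrt\delta$, converge weakly in $W^{1,2}$ to a pair $u$ of functions on the two spheres. By \eqref{eq}, $u\in W^{2,2}$. On each sheet, the weak $L^2$ limits of $N_t$, $\rho N_\rho$ and $H$, divided by $\sqrt\delta$, are the linear expressions in $u$ that one obtains for the normal graph of $\sqrt\delta\,u$.

Away from $\Gamma$, the surface is a smooth graph by Lemma \ref{limits}(3), with $W^{2,2}$ norm $O(\sqrt\delta)$. There the convergence of $N_t$ and $N_\rho$ is strong. The convergence of $\rho N_\rho$ is strong near $\Gamma$ too. Indeed, in a chart, Proposition \ref{cross} gives
\begin{equation}\label{tube}
\int_{\{\rho<\rho_0\}}(x'\cdot N)^2\le C\sum_j\int_{\{|x_2|<\rho_0\}}u_j^2+C\rho_0^2\delta+C\delta^{3/2}\le(C\rho_0^{1/2}+o(1))\delta .
\end{equation}

Let $\sigma_0,\sigma_1,\sigma_2$ be the limits of the measures $N_t^2\mu/\delta$, $HN_t\mu/\delta$, $H^2\mu/\delta$, minus the corresponding products of weak limits. Then $\sigma_0$ is carried by $\Gamma$, and $\sigma_1(E)^2\le\sigma_0(E)\sigma_2(E)$ for all Borel sets $E$.

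\begin{lemma}\label{tension}
We have $\sigma_0=\phi^2dt$, where $\phi\in W^{1,2}(\Gamma)$ is positive and
\[
\int_\Gamma(\phi^2-4\phi'^2)\,dt\ge1,\qquad\int_\Gamma\phi^{-2}dt\le4\pi^2 .
\]
\end{lemma}

\begin{proof}
Let $X=f\partial_\rho+h\partial_t$ be supported near $\Gamma$, where $f$ and $h$ are functions of $(\rho,t)$, odd and even in $\rho$ respectively. Write $\dv^\circ$ for the divergence on the hemisphere with coordinates $(\rho,t)$. As in \eqref{axi}, $\dv_\Sigma X-\dv^\circ X$ is a quadratic form in $(N_t,\rho N_\rho)$ with smooth coefficients. Its $N_t^2$ coefficient on $\Gamma$ is $\partial_\rho f-\partial_th$. Hence
\begin{equation}\label{limid}
\lim\frac1\delta\int\dv^\circ X\,d\mu=\mathcal B_X(u)+\int h\,d\sigma_1-\int(\partial_\rho f-\partial_th)\,d\sigma_0 ,
\end{equation}
where $\mathcal B_X$ is a continuous quadratic form on $W^{2,2}$. For a smooth pair $\tilde u$, the union of the two normal graphs of $\sqrt\delta\,\tilde u$ satisfies the same identity, with $\tilde u$ in place of $u$ and without the last two terms.

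First take $\dv^\circ X=0$; a stream function allows us to prescribe $h$ on $\Gamma$. The comparison with smooth graphs shows that $\mathcal B_X=0$. So $\int h\,d\sigma_1=-2\int\partial_th\,d\sigma_0$, that is, $2\sigma_0'=\sigma_1$. Thus $\sigma_0$ has a bounded density $\phi^2$. Since $\sigma_1^2\le\sigma_0\sigma_2$, this density is absolutely continuous, $\phi\in W^{1,2}$, and $\sigma_2\ge16\phi'^2dt$.

Next take $h=0$ and $f=f(\rho)$, with $f=\tan\rho$ near $\Gamma$. Then $m=1-\dv^\circ X$ vanishes near $\Gamma$, and is even under reflection in each of the two spheres. So $\int m\,d\mu-8\pi$ equals $\delta$ times a continuous quadratic form in $u$, plus $o(\delta)$. Adding \eqref{limid} and $\frac14\int H^2$ gives
\[
-1=\lim\frac{\W(\Sigma)-8\pi}\delta=\mathcal Q(u)+\tfrac14\sigma_2(S^3)-\sigma_0(\Gamma),
\]
where $\mathcal Q$ is a continuous quadratic form on $W^{2,2}$. Each of two smooth graphs has energy at least $4\pi$, so $\mathcal Q\ge0$. This proves the first inequality.

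If $\phi$ vanished at a point, Wirtinger's inequality would give $\int\phi^2\le4\int\phi'^2$. So $\phi>0$. Let $y'=\pi\phi^{-2}/\int\phi^{-2}$. The function $\phi e^{iy}$ changes sign when $t$ increases by $2\pi$. Wirtinger's inequality for this function reads
\begin{equation}\label{circle}
\int_\Gamma(\phi^2-4\phi'^2)\,dt\le4\pi^2\Big/\int_\Gamma\phi^{-2}dt ,
\end{equation}
which gives the second inequality.
\end{proof}

\subsection{Counting the handles}

\begin{lemma}\label{count}
The limit $\nu$ of the measures $\frac\delta{8\pi}|\mathring A|^2\mu$ is carried by $\Gamma$, and $\nu\le\fs(\vartheta)\,\phi^{-2}dt$.
\end{lemma}

\begin{proof}
By symmetry it suffices to work in $B_2$, in the Euclidean chart. The part of $\lim N_1^2\mu/\delta$ carried by the axis is $\sigma(x_1)dx_1$, where $\sigma$ is continuous and positive. Scaling by the conformal factor shows that $dx_1/\sigma=dt/\phi^2$.

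Fix $K$, and let $\mathcal N$ be the set where $|A|\ge1/(K\delta)$. By \eqref{jac}, the complement of the $2K\delta$-neighbourhood of $\mathcal N$ contributes at most $C/K^2$ to $\nu$.

Take any sequence of points $q\in\mathcal N$. They converge to a point $t_0e_1$ of the axis. By Lemma \ref{necks} and \eqref{comp}, the surfaces $(\Sigma-q)/\delta$ converge smoothly to a non-flat minimal surface $M$, which has density two at infinity. In the rest of this paragraph and the next, $D$, $Y$, $\Theta$ and $r$ refer to the centre $q$. Condition \eqref{ends} holds for this centre: at the inner radius because of $M$, and at the outer radius by the second identity in \eqref{mono}. So Lemma \ref{decay} gives $\hD(r)\le C\delta/r$ for $r\le1$. By Lemma \ref{theta}(1), $\Theta(r)\ge c$ for $C\delta\le r\le1$. At these radii we are therefore in case (II), and by Lemma \ref{excess} the optimal cones at the scales $r$ and $r/2$ differ by $O(\sqrt{\delta/r})$. Hence $M$ is asymptotic to the limit of $\bC$. By Theorem \ref{bi}, it is a Scherk surface with angle $\vartheta$ and axis parallel to $e_1$. Let $L$ be its period.

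We claim that $\fs(\vartheta)L\ge\sigma(t_0)$. Estimate \eqref{tube} also holds about the centre $q$, since \eqref{hyp} does. So the part of $\lim N_r^2\mu/\delta$ carried by the axis is again $\sigma\,dx_1$, away from $t_0e_1$. By \eqref{YZ}, for any $\eta>0$,
\[
\liminf_{g\to\infty}\frac{Y(r)}\delta\ge4(1-\eta)\int_{r<|t-t_0|<1}\frac{\sigma(t)}{|t-t_0|^2}\,dt-C_\eta .
\]
Multiplied by $r$, the right side tends to $8(1-\eta)\sigma(t_0)$ as $r\to0$. Now apply \eqref{sum} with $T=\delta$ and $\omega(r)=r+\delta/r$, from a small fixed $r_2$ down to a dyadic $r_1$ comparable to $K_1\delta$. The error is at most $C\delta(r_2^\gamma+K_1^{-\gamma})$. Let $g\to\infty$, then $K_1\to\infty$, $r_2\to0$ and $\eta\to0$. By Lemma \ref{scherklemma} we get $8\fs(\vartheta)L\ge8\sigma(t_0)$, as claimed.

Consequently, over one period of $M$,
\begin{equation}\label{ratio}
\frac1{8\pi}\int|A|^2=1=\frac1{\fs(\vartheta)L^2}\int N_1^2\le\frac{\fs(\vartheta)}{\sigma(t_0)^2}\int N_1^2 .
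\end{equation}
The periods of all such limits lie in a compact subset of $(0,\infty)$ that depends on $K$.

Cut space into slabs of width $K_2\delta$ perpendicular to $e_1$, with $K_2$ large in terms of $K$. Whenever a slab meets the $2K\delta$-neighbourhood of $\mathcal N$, intersect it with the cylinder of radius $K_2\delta$ about the axis of the approximating Scherk surface. Keep one such box for each Scherk axis in each slab. The convergence to $M$ holds on every fixed multiple of the scale $\delta$. So for large $g$ the boxes are disjoint, and they cover the neighbourhood. On each box, \eqref{ratio} holds up to a factor that tends to $1$ as $K_2\to\infty$. Summing over the boxes, and then letting $K_2\to\infty$ and $K\to\infty$, we obtain
\[
\nu\le\frac{\fs(\vartheta)}{\sigma^2}\,\sigma\,dx_1=\fs(\vartheta)\,\phi^{-2}dt.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{shape}]
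By \eqref{lower} and Lemmas \ref{count}, \ref{tension} and \ref{scherklemma},
\[
4\pi\log2\le\lim g\delta=\nu(\Gamma)\le\fs(\vartheta)\int_\Gamma\phi^{-2}dt\le4\pi^2\fs(\vartheta)\le4\pi\log2 .
\]
Every sequence of minimizers with $g\to\infty$ has a subsequence to which this applies. This proves Theorem \ref{main}.

All the inequalities above are equalities. Hence $\vartheta=\pi/2$, $\nu=\fs(\vartheta)\phi^{-2}dt$, and equality holds in \eqref{circle}. The last fact means that $\phi e^{iy}=c_1e^{it/2}+c_2e^{-it/2}$. So $\phi^{-2}dt$ is a multiple of a Poisson measure on $\Gamma$, and a fixed M\"obius transformation that preserves $\Gamma$ makes it uniform. This transformation maps the two spheres to two orthogonal great spheres through $\Gamma$. Together with Lemma \ref{necks}, \eqref{comp} and Lemma \ref{limits}(3), this proves Theorem \ref{shape}.
\end{proof}

\begin{thebibliography}{Si93b}
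\bibitem[Al72]{Al72} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem[Al86]{Al86} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986), 1--28.
\bibitem[AA]{AA} W. K. Allard and F. J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. 34 (1976), 83--97.
\bibitem[BK]{BK} M. Bauer and E. Kuwert, \emph{Existence of minimizing Willmore surfaces of prescribed genus}, Int. Math. Res. Not. (2003), 553--576.
\bibitem[BeK]{BeK} S. Becker-Kahn, \emph{Transverse singularities of minimal two-valued graphs in arbitrary codimension}, J. Differential Geom. 107 (2017).
\bibitem[Bi]{Bi} Y. Bi, \emph{Minimal surfaces with density two at infinity}, arXiv:2611.08212.
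\bibitem[BZ]{BZ} Y. Bi and J. Zhou, \emph{Bi-Lipschitz regularity of 2-varifolds with the critical Allard condition}, arXiv:2212.03043.
\bibitem[EHL]{EHL} P. Exner, E. M. Harrell and M. Loss, \emph{Optimal eigenvalues for some Laplacians and Schr\"odinger operators depending on curvature}, Oper. Theory Adv. Appl. 108 (1999), 47--58.
\bibitem[HHT]{HHT} L. Heller, S. Heller and M. Traizet, \emph{Area estimates for high genus Lawson surfaces via DPW}, J. Differential Geom. 124 (2023), 1--35.
\bibitem[Ku]{Ku} R. Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. 138 (1989), 317--345.
\bibitem[KW]{KW} R. Kusner and P. Wang, \emph{Willmore stability of minimal surfaces in the $n$-sphere}, arXiv:2611.26238.
\bibitem[KLS]{KLS} E. Kuwert, Y. Li and R. Sch\"atzle, \emph{The large genus limit of the infimum of the Willmore energy}, Amer. J. Math. 132 (2010), 37--51.
\bibitem[KS]{KS} E. Kuwert and R. Sch\"atzle, \emph{The Willmore flow with small initial energy}, J. Differential Geom. 57 (2001), 409--441.
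\bibitem[La]{La} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970), 335--374.
\bibitem[LY]{LY} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982), 269--291.
\bibitem[MN]{MN} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. 179 (2014), 683--782.
\bibitem[MW]{MW} W. H. Meeks III and M. Wolf, \emph{Minimal surfaces with the area growth of two planes: the case of infinite symmetry}, J. Amer. Math. Soc. 20 (2007), 441--465.
\bibitem[Me]{Me} U. Menne, \emph{A Sobolev Poincar\'e type inequality for integral varifolds}, Calc. Var. Partial Differential Equations 38 (2010), 369--408.
\bibitem[Si83]{Si83} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem[Si93]{Si93} L. Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993), 281--326.
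\bibitem[Si93b]{Si93b} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.
\bibitem[Wh]{Wh} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009), 41--62.
\end{thebibliography}

\end{document}
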